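\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Morse index and topology in four-manifolds]{Morse index and universal topological bounds for minimal hypersurfaces in four-manifolds}
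\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a closed, connected, orientable, two-sided minimal hypersurface immersed in a Riemannian $4$-manifold $M$. We prove the following, with an absolute constant $C$:
\begin{itemize}
\item[(i)] if $M$ has non-negative scalar curvature, then the simplicial volume of $\Sigma$ is at most $C$ times its Morse index;
\item[(ii)] if $M$ has non-negative Ricci curvature and $\Sigma$ has index one, then $b_1(\Sigma)$ exceeds the number of $S^1\times S^2$ summands of $\Sigma$ by at most $C$.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Min-max theory produces minimal hypersurfaces of known Morse index, and one would like to read off their topology from that number. In ambient dimension three this can be done with universal constants. If the Ricci curvature is positive, a closed orientable two-sided minimal surface of index one has genus at most three \cite{Yau87,Ros06}, and Caniato \cite{Can26} recently showed that the genus is always at most eight times the index.

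In higher dimensions the known estimates depend on the ambient geometry. Ambrozio--Carlotto--Sharp \cite{ACS18} bound the first Betti number by the index in special ambient spaces, and Song \cite{Son23} bounds all Betti numbers, in ambient dimension at most seven, with a constant depending on the metric and on the area. A folklore conjecture predicted a universal bound for $b_1$ when the index is one and the Ricci curvature is positive, see \cite[Section 8]{Nev14}. It was disproved by Maximo, Reiser and Semola \cite{MRS25}. In dimension four they realise $(S^3/\Gamma)\#(-S^3/\Gamma)\#_\ell(S^1\times S^2)$ with index one, for every $\ell$.

These $3$-manifolds all carry positive scalar curvature, as stable hypersurfaces in a $4$-manifold of positive scalar curvature must by Schoen--Yau \cite{SY79}. As far as we know, no closed orientable $3$-manifold has been excluded so far in index one. We show that universal bounds do hold in dimension four, once the summands of positive scalar curvature are disregarded.

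Let $N$ be a closed orientable $3$-manifold. We write $\ell(N)$ for the number of $S^1\times S^2$ summands in its prime decomposition, and $\|N\|$ for its simplicial volume. The latter is a fixed multiple of the total volume of the hyperbolic pieces of $N$.

\begin{maintheorem}\label{T:vol}
There is an absolute constant $C$ with the following property. If $\Sigma$ is a closed, connected, orientable, two-sided minimal hypersurface immersed in a Riemannian $4$-manifold $M$ with $\scal_M\ge0$, then
\[
\|\Sigma\|\le C\,\mathrm{index}(\Sigma)\,.
\]
\end{maintheorem}

The second theorem says that, in dimension four, the summands used in \cite{MRS25} are the only reason why the folklore conjecture fails.

\begin{maintheorem}\label{T:betti}
There is an absolute constant $C$ with the following property. If $\Sigma$ is as in Theorem \ref{T:vol}, $\Ric_M\ge0$ and $\mathrm{index}(\Sigma)\le1$, then
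\[
b_1(\Sigma)\le\ell(\Sigma)+C\,.
\]
\end{maintheorem}

\begin{maincorollary}
A hypersurface as in Theorem \ref{T:betti} is the connected sum of a manifold of positive scalar curvature and a manifold $X$ with $b_1(X)+\|X\|\le C$. In particular it cannot be a hyperbolic manifold of large volume, the product of a circle and a surface of large genus, or a connected sum of many $3$-tori.
\end{maincorollary}

The manifold $M$ need not be complete, since it enters only through the Gauss equation. Let $R$ be the scalar curvature of $\Sigma$ and let $V=|\II|^2+\Ric_M(\nu,\nu)$, so that the index counts the negative eigenvalues of $-\Delta-V$. Then
\begin{equation}\label{E:Gauss}
R+2V=\scal_M+|\II|^2\,,\qquad R+V=\scal_M-\Ric_M(\nu,\nu)\,.
\end{equation}
By the first identity, Theorem \ref{T:vol} follows from the case $\gamma=\frac12$ of an intrinsic statement.

\begin{maintheorem}\label{T:spec}
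For every $\gamma>\frac14$ there is $c(\gamma)>0$ such that, on every closed orientable Riemannian $3$-manifold $(N,g)$, the operator $-\Delta+\gamma R$ has at least $c(\gamma)\|N\|$ negative eigenvalues.
\end{maintheorem}

A non-zero mean curvature only increases the right-hand sides in \eqref{E:Gauss}. Hence both bounds also apply to volume-preserving stable hypersurfaces of constant mean curvature, for which $-\Delta-V$ has at most one negative eigenvalue. The linear growth in Theorem \ref{T:vol} is optimal. Indeed, a hyperbolic manifold $(N,g)$ is totally geodesic for the metric $dt^2+(1-3t^2)g$, which has positive Ricci curvature near $t=0$, and in finite covers its index grows at most linearly with the degree.

Perelman's work bounds $\|N\|$ by $\int R_-^{3/2}$, and the analogue in all dimensions was recently announced in \cite{OAI26}. This integral is not controlled by the number of negative eigenvalues, and bridging that gap is the content of Theorem \ref{T:spec}. The closest spectral result we know of is due to B\"ar--Dahl \cite{BD03}, who bound the $\hat A$-genus by the number of small eigenvalues of the conformal Laplacian.

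Both proofs run the Ricci flow and use the conjugate heat equation to carry test functions back to the initial metric, in the spirit of the Alon--Boppana bound for graphs \cite{Nil91}. Perelman's monotonicity formula \cite{Per02} controls their energy. For Theorem \ref{T:spec}, two conformal changes give a metric with $R\ge-V$ such that $\int V$ is bounded by the index and sets carrying little of $V$ are stable. We then show that the flow smooths $V$ for a definite time. For Theorem \ref{T:betti}, Stern's inequality \cite{Ste22} is applied at a later time to harmonic forms with no flux through spheres, and we show that the resulting test functions do not mix on their way back.

The constants we obtain are very large. We do not decide which $3$-manifolds of positive scalar curvature occur with index one \cite[Question 1.1]{MRS25}, and the following also remains open.

\begin{question}
Does $b_1(\Sigma)\le\ell(\Sigma)+C\,\mathrm{index}(\Sigma)$ hold in every $4$-manifold of positive Ricci curvature, with an absolute constant $C$? Does Theorem \ref{T:vol} hold in higher dimensions?
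\end{question}

Section \ref{S:prel} collects estimates for the conjugate heat equation. Theorem \ref{T:spec} is proved in Section \ref{S:vol} and Theorem \ref{T:betti} in Section \ref{S:betti}. Appendix \ref{S:app} explains why the singularities of the flow do not affect the computations.

\section{Preliminaries}\label{S:prel}

Throughout, $(N,g)$ is a closed, connected, oriented Riemannian $3$-manifold, and $D(\phi)=\int_N|\nabla\phi|^2$ for scalar or vector-valued $\phi$. We set $b(N)=b_1(N)-\ell(N)$. Both $b$ and the simplicial volume \cite{Gro82} are additive under connected sum and vanish on manifolds of positive scalar curvature. For disconnected manifolds we add over the components. Perelman's work determines the Yamabe invariant when it is non-positive \cite[Section 8]{Per03}, \cite[Section 93]{KL08}. Together with H\"older's inequality this gives
\begin{equation}\label{E:Yamabe}
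\|Y\|\le C\int_YR_-^{3/2}
\end{equation}
for every closed oriented Riemannian $3$-manifold $Y$.

Let $\M$ be the singular Ricci flow of Kleiner--Lott starting at $(N,g)$, with time slices $\M_t$. It satisfies $R\ge-3/(2t)$. A time $t$ is \emph{regular} if $\M_t$ is compact. Almost every time is regular, and at regular times
\begin{equation}\label{E:top}
\|\M_t\|=\|N\|\,,\qquad b(\M_t)=b(N)\,.
\end{equation}
For all functions used below, the maximum principle and integration by parts are valid as on a closed smooth flow. These facts are justified in Appendix \ref{S:app}.

Write $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$. A single integral is taken over a time slice, indicated by $|_t$ when necessary. We have
\begin{equation}\label{E:dual}
\frac{d}{dt}\int hU=\int(U\,\Box h-h\,\Box^*U)\,.
\end{equation}
If $\Box^*u=0$ and $\Box^*(up)=\sigma$, then
\begin{equation}\label{E:chain}
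\Box^*\big(u\,\Phi(p)\big)=\Phi'(p)\,\sigma-u\,\Phi''(p)|\nabla p|^2\,.
\end{equation}
A smooth function $V\ge0$ on $N$ with $R\ge-V$ is always extended to $\M$ by $\Box V=0$. Since $\Box R=2|\Ric|^2$, the inequality $R\ge-V$ holds at all times. By \eqref{E:dual}, $\int Vu$ is constant in time if $\Box^*u=0$.

For $U=e^{-F}$ we put $S=R+\Delta F$ and
\begin{gather*}
v(U)=\sqrt U\,\big(-4\Delta\sqrt U+R\sqrt U\big)=(2S-R-|\nabla F|^2)\,U\,,\\
\F(U)=\int v(U)=\int\big(4|\nabla\sqrt U|^2+RU\big)=\int SU\,.
\end{gather*}
If $\Box^*U=\sigma$, then
\begin{equation}\label{E:Perelman}
\Box^*v(U)\le-\tfrac23S^2U+\frac{v(U)}{U}\,\sigma-2\operatorname{div}\big(U\nabla(\sigma/U)\big)\,.
\end{equation}
For $\sigma=0$ this follows from Perelman's identity $\Box^*v=-2|\Ric+\nabla^2F|^2U$, see \cite[Sections 1 and 9]{Per02}. The remaining terms are the linearisation of $v$ at $U$ in the direction $\sigma$. In particular, if $\Box^*u=0$, then $\F(u)$ and $\int v(u)_+$ are non-decreasing in $t$.

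The first lemma is a form of the Harnack inequality of Cao \cite{Cao08} and Kuang--Zhang \cite{KZ08}.

\begin{lemma}\label{L:Harnack}
Let $s$ be regular and let $\Box^*u=0$ on $[0,s]$, with $u$ smooth and positive on $\M_s$. Then $v(u)\le24u/(s-t)$.
\end{lemma}
\begin{proof}
Let $\tau=s-t\le s/2$, so that $R\ge-3/(2\tau)$. Where $v\ge12u/\tau$ we have $S\ge5/\tau$, and hence $\Box^*(v-12u/\tau)\le(-\frac23S^2+12\tau^{-2})u\le0$. Thus $(v-12u/\tau)_+$ is a subsolution that vanishes near $t=s$, so it vanishes on $[s/2,s)$. On $[0,s/2]$ the inequality $v\le24u/s$ is preserved because $\Box^*v\le0$.
\end{proof}

The second estimate in the next lemma is close to an integral bound of Bamler \cite{Bam20}.

\begin{lemma}\label{L:kernel}
Let $u$ be the conjugate heat kernel based at a point of $\M_t$. Let $t-\tau$ be a regular time at which $\tau R\ge-L$. At this time, $\F(u)\le3/(2\tau)$ and $\int\sqrt u\le C(L)\tau^{3/4}$.
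\end{lemma}
\begin{proof}
Since $\int u=1$, \eqref{E:Perelman} gives $\frac{d}{dt}\F\ge\frac23\F^2$, which implies the first bound. Write $u=(4\pi\tau)^{-3/2}e^{-f}$. We divide Perelman's Harnack inequality $\tau v(u)\le(3-f)u$ by $\sqrt u$ and integrate, to get $\int f\sqrt u\le(L+3)\int\sqrt u$. By Jensen's inequality,
\[
1=(4\pi\tau)^{-3/4}\int e^{-f/2}\sqrt u\ge(4\pi\tau)^{-3/4}e^{-(L+3)/2}\int\sqrt u\,.\qedhere
\]
\end{proof}

Finally, we need a monotonicity formula that allows a source.

\begin{lemma}\label{L:source}
Let $\Box^*U=\sigma\ge0$, let $0<\lambda\le1$ and put $\F_\lambda(U)=\F(U)+\lambda\int RU$. Then
\[
-\frac{d}{dt}\F_\lambda(U)\le\frac3\lambda\int\frac{\sigma^2}{U}-\int\big(|R|+|\nabla\log U|^2\big)\sigma\,.
\]
\end{lemma}
\begin{proof}
By \eqref{E:dual}, \eqref{E:Perelman} and $\Box R\ge\frac23R^2$, the left-hand side is at most
\[
\int\Big(2S\sigma-\tfrac23S^2U-(1-\lambda)R\sigma-\tfrac23\lambda R^2U-|\nabla\log U|^2\sigma\Big)\,.
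\]
Now use $2S\sigma\le\frac23S^2U+\frac32\sigma^2/U$ and $2|R|\sigma\le\frac23\lambda R^2U+\frac3{2\lambda}\sigma^2/U$.
\end{proof}

\section{Proof of Theorem \ref{T:spec}}\label{S:vol}

We may assume that $N$ is connected and $\|N\|>0$. Let $I$ be the number of negative eigenvalues of $-\Delta+\gamma R$, and fix $\alpha\in(0,\frac14]$ with $\frac14+\alpha<\gamma$. The first conformal change reduces the problem to a potential of one sign.

\begin{lemma}\label{L:conf1}
There are a metric conformal to $g$ and a smooth function $V>0$ such that, for this metric, $R\ge-V$ and the problem $-\Delta\chi=\mu V\chi$ has at most $I$ eigenvalues $\mu<\frac14+\alpha$.
\end{lemma}
\begin{proof}
Let $\mathcal Y(\phi)=\int(8|\nabla\phi|^2+R\phi^2)$. This form takes negative values, for otherwise some conformal metric would have $R\ge0$, contradicting \eqref{E:Yamabe}. Let $w$ minimise $\mathcal Y$ among functions with $|w|\le1$. Then $w\ne0$, and we may take $w\ge0$. By the regularity theory of the obstacle problem, $w\in W^{2,p}$ for all $p<\infty$ and
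\[
-8\Delta w+Rw=-V_0w\,,
\]
where $V_0\ge0$ is bounded and vanishes on $\{w<1\}$. The Harnack inequality gives $w>0$. We have $\mathcal Y(w\eta)=\int w^2(8|\nabla\eta|^2-V_0\eta^2)$ for all $\eta$, and in particular $V_0\not\equiv0$.

Let $\eta\ne0$ be a linear combination of solutions of
\begin{equation}\label{E:weighted}
-\operatorname{div}(w^2\nabla\chi)=\mu V_0w^2\chi
\end{equation}
with $\mu<\gamma$. Then $\log w\cdot\operatorname{div}(w^2\nabla\eta)=0$ almost everywhere, so that
\[
\int w^2\langle\nabla\log w,\nabla\eta^2\rangle=-2\int w^2|\nabla\eta|^2\log w\ge0\,.
\]
The left-hand side is the cross term in $D(w\eta)$. Hence $D(w\eta)\ge\int w^2|\nabla\eta|^2$, and
\[
D(w\eta)+\gamma\int Rw^2\eta^2=\gamma\mathcal Y(w\eta)-(8\gamma-1)D(w\eta)\le\int w^2\big(|\nabla\eta|^2-\gamma V_0\eta^2\big)<0\,.
\]
So \eqref{E:weighted} has at most $I$ eigenvalues below $\gamma$.

Choose smooth positive $w_k\to w$ in $W^{2,4}$, and smooth positive $V_k\to V_0$ in $L^4$ with $-8\Delta w_k+Rw_k\ge-V_kw_k$. The metric $w_k^4g$ has scalar curvature at least $-w_k^{-4}V_k$. Its eigenvalue problem with weight $w_k^{-4}V_k$ is \eqref{E:weighted} with $(w_k,V_k)$ in place of $(w,V_0)$. By Rellich's theorem, this problem has at most $I$ eigenvalues below $\frac14+\alpha$ when $k$ is large.
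\end{proof}

The second conformal change removes all instability below the unit scale. We write $\|\phi\|_V^2=\int_NV\phi^2$.

\begin{lemma}\label{L:conf2}
There are a metric conformal to $g$, a smooth $V>0$ with $R\ge-V$ and $\int V\le8I/\alpha^2$, and finitely many functions $\chi_j$, orthonormal in $L^2(V)$, such that
\begin{equation}\label{E:normal}
\sum_j\chi_j^2\le1\,,\qquad\F(\phi^2)\ge\alpha\|\phi\|_V^2-\|\Pi\phi\|_V^2\quad\text{for all }\phi\in W^{1,2}(N)\,.
\end{equation}
Here $\Pi$ is the orthogonal projection of $L^2(V)$ onto the span of the $\chi_j$.
\end{lemma}
\begin{proof}
Start from Lemma \ref{L:conf1}, and let $\chi_j$ be the orthonormal eigenfunctions with $\mu<\frac14+\alpha$. Then
\[
\F(\phi^2)\ge4D(\phi)-\|\phi\|_V^2\ge4\alpha\|\phi\|_V^2-2\|\Pi\phi\|_V^2\,.
\]
One of the $\chi_j$ is constant, so $X=(\sum\chi_j^2)^{1/2}$ is smooth and positive. It satisfies $-\Delta X\le\frac12VX$ and $\|X\|_V^2\le I$. Solve
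\[
-\Delta w+\tfrac\alpha2Vw=VX\,.
\]
The maximum principle gives $w\ge X$, and testing with $w$ gives $\|w\|_V\le\frac2\alpha\|X\|_V$. Moreover $\Delta w\le\frac\alpha2Vw$.

Set $\hat g=w^4g$, $\hat V=2w^{-4}V$ and $\hat\chi_j=\chi_j/(\sqrt2w)$. Then $\hat R=w^{-4}(R-8\Delta w/w)\ge-\hat V$, and the integral of $\hat V$ with respect to $\hat g$ is $2\|w\|_V^2\le8I/\alpha^2$. The $\hat\chi_j$ are orthonormal and $\sum\hat\chi_j^2\le1$. For $\phi=w\eta$,
\[
\hat\F(\eta^2)=\F(\phi^2)-4\int\frac{\Delta w}{w}\phi^2\ge2\alpha\|\phi\|_V^2-2\|\Pi\phi\|_V^2=\alpha\|\eta\|_{\hat V}^2-\|\hat\Pi\eta\|_{\hat V}^2\,.\qedhere
\]
\end{proof}

Theorem \ref{T:spec} follows from Lemma \ref{L:conf2} and the next proposition.

\begin{proposition}
Suppose that $V>0$ is smooth, that $R\ge-V$, and that \eqref{E:normal} holds. Then $\|N\|\le C(\alpha)\int_NV$.
\end{proposition}
\begin{proof}
Assume again that $\|N\|>0$. The constant $L\ge60$, to be fixed in Step 3, and the constants $c,C$ depend only on $\alpha$. Define $B$ on $\M$ by
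\[
\Box B=V^2\,,\qquad B|_0=0\,.
\]
Since $\Box(tV^2)\le V^2$, we have $tV^2\le B$. The regular slices are non-empty and $V\ge\min_NV$, so the inequality $B\le LV$ eventually fails. By the maximum principle, $\sup_{\M_t}B/V$ grows at rate at most $\max_NV$. Hence there is a regular time $s>0$ such that
\begin{equation}\label{E:Kato}
B\le LV\quad\text{and}\quad tV\le L\quad\text{on }\M_{\le s}\,,\qquad\max_{\M_s}B/V>L-1\,.
\end{equation}

\emph{Step 1: it suffices to show that $s\ge c$.} The function $h=Ve^{-B/V}$ is convex in $(V,B)$, so $\Box h\le-Vh$. Solve $\Box^*\tilde u=-V\tilde u$ with $\tilde u|_s=1$. Then $\tilde u\le1$ because $R+V\ge0$, and $\int h\tilde u$ is non-increasing by \eqref{E:dual}. Thus $\int V|_s\le e^L\int_NV$. By \eqref{E:Yamabe} and \eqref{E:top},
\[
\|N\|\le C\int V^{3/2}\Big|_s\le Cs^{-1/2}\int_NV\,.
\]

\emph{Step 2: choice of a base point.} Let $\Lambda(t)=\log(es/t)$ and $\beta=L-3+2\Lambda^{-1/2}$. Then $\beta(s)=L-1$, $\beta'=\Lambda^{-3/2}/t$ and $\Box(B-\beta V)=V(V-\beta')$. If $V\le\beta'$ held wherever $B>\beta V$, the maximum principle would give $B\le\beta V$, contradicting \eqref{E:Kato}. So there are $t<s$ and $x\in\M_t$ such that, with $E=V(x)$ and $a=\Lambda(t)^{-3/4}\le1$,
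\begin{equation}\label{E:point}
B(x)>(L-3)E\,,\qquad a^2<tE\le L\,.
\end{equation}
After moving $x$ slightly, $t/2$ is regular. From now on $t$ is fixed, and $\iint$ denotes integration over $\M_{\le t/2}$.

Let $u=U_0$ be the conjugate heat kernel based at $x$, so that $\int Vu=E$ at all times. For $k=1,2,3$ define
\[
\Box^*U_k=kVU_{k-1}\,,\qquad U_k|_{t/2}=a^ku\,,\qquad E_k=\int VU_k\Big|_0\,,
\]
and put $E_0=E$. (One can think of $U_k/u$ as the $k$-th moment of $a+\int V$ along Brownian paths. The next estimate is then Khas'minskii's lemma.) By \eqref{E:dual} and \eqref{E:Kato},
\[
E_k=a^kE+k\iint V^2U_{k-1}\,,\qquad\iint V^2U_k=\int BU_k\Big|_{t/2}+\iint B\,\Box^*U_k\le LE_k\,.
\]
Therefore $E_1,E_2,E_3\le CE$. On the other hand,
\[
E_1\ge\iint V^2u=B(x)-\int_{t/2}^t\!\int V^2u\ge(L-3-L\log2)E\ge\tfrac14LE\,.
\]
By \eqref{E:chain}, $\Box^*(U_1^2/u)\le2VU_1$, so $U_1^2\le uU_2$. This in turn gives $\Box^*(U_2^{3/2}u^{-1/2})\le3VU_2$, so $U_2^3\le uU_3^2$. In particular $E_2\ge E_1^2/E\ge\frac14LE_1$.

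\emph{Step 3: the test function $\phi=\sqrt{U_2}|_0$.} We apply Lemma \ref{L:source} to $U_2$ with $\lambda=\alpha/2$. Here $\sigma=2VU_1\ge2aVu$ and $\sigma^2/U_2\le4V^2u$. Since $\F_\lambda\le(1+\lambda)\F$, Lemma \ref{L:kernel} and \eqref{E:point} give $\F_\lambda(U_2)|_{t/2}\le6a^2/t\le6E$. Hence
\[
\F_\lambda(\phi^2)+2a\iint Vu\big(|R|+|\nabla\log U_2|^2\big)\le6E+\frac{24}\alpha E_1\le\frac\alpha4E_2\,,
\]
where we fix $L$ so large that the last inequality holds. As $\|\phi\|_V^2=E_2$ and $R\ge-V$, \eqref{E:normal} gives $\F_\lambda(\phi^2)\ge\frac\alpha2E_2-\|\Pi\phi\|_V^2$. We conclude that
\begin{equation}\label{E:heavy}
\|\Pi\phi\|_V^2\ge\frac\alpha4E_2\,,\qquad\iint Vu\big(|R|+|\nabla\log U_2|^2\big)\le\frac{CE}a\,.
\end{equation}
Let $G=\{u\le16E/\alpha\}\subset N$. Then $\int_{N\setminus G}V\le\alpha/16$. Using $\sum\chi_j^2\le1$ and Cauchy--Schwarz, we get $\|\Pi(\phi1_{N\setminus G})\|_V^2\le\frac\alpha{16}E_2$. By \eqref{E:heavy} and H\"older's inequality,
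\[
\frac\alpha{16}E_2\le\|\phi1_G\|_V^2=\int_GVU_2\le\Big(\int_GVu\Big)^{1/3}E_3^{2/3}\,.
\]
Consequently
\begin{equation}\label{E:G}
\int_GVu\ge cE\,.
\end{equation}

\emph{Step 4: $u$ is rarely much smaller than $t^{-3/2}$.} Let $H=\log(1+t^{-3/2}/u)$. As a function of $\log u$ it satisfies $-1\le H'\le0\le H''$, so
\[
\Box^*(uH)=-u\big((H'+H'')|\nabla\log u|^2+H'R\big)\le u\big(|\nabla\log u|^2+|R|\big)\,.
\]
By \eqref{E:chain}, $\Box^*(u\log(U_2/u))\ge u|\nabla\log(U_2/u)|^2$. Pairing with $V$ and using Jensen's inequality,
\[
\iint Vu\,|\nabla\log(U_2/u)|^2\le E\log\frac{E_2}{a^2E}\le\frac{CE}a\,.
\]
Together with \eqref{E:heavy} this gives $\iint V\,\Box^*(uH)\le CE/a$. At time $t/2$, Lemma \ref{L:kernel} gives $\int uH^2\le Ct^{-3/4}\int\sqrt u\le C$. Hence $\int VuH|_{t/2}\le C(E/t)^{1/2}\le CE/a$, and \eqref{E:dual} yields
\[
\int VuH\Big|_0\le\frac{CE}a\,.
\]
On $G$ we have $t^{3/2}u\le C\sqrt t$, so $H\ge\frac12\log(1/t)-C$ there. Since $H\ge0$ everywhere, \eqref{E:G} implies $\log(1/t)\le C/a=C\Lambda(t)^{3/4}$. Finally,
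\[
\log(1/s)=\log(1/t)-\Lambda(t)+1\le C\Lambda(t)^{3/4}-\Lambda(t)+1\le C\,.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T:betti}}\label{S:betti}

We begin on a fixed closed oriented Riemannian $3$-manifold $Y$, possibly disconnected. Let $\mathcal H$ be the space of harmonic $1$-forms $\omega$ with $\int_S*\omega=0$ for every embedded $2$-sphere $S$. Classes in $H^2(Y;\R)$ pulled back from the aspherical prime summands vanish on spheres, so $\dim\mathcal H\ge b(Y)$.

\begin{lemma}\label{L:Stern}
Every $\omega\in\mathcal H$ satisfies $\int_{\{\omega\ne0\}}\big(|\nabla\omega|^2/|\omega|+R|\omega|\big)\le0$.
\end{lemma}
\begin{proof}
We may assume that $Y$ is connected and $\omega\neq0$. Take harmonic forms $\omega_k\to\omega$ with rational periods. Each is the differential of a harmonic map $h_k$ to a circle. Stern's inequality \cite[Theorem 1.1]{Ste22} and the coarea formula give
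\[
\int_{\{\omega_k\ne0\}}\Big(\frac{|\nabla\omega_k|^2}{|\omega_k|}+R|\omega_k|\Big)\le4\pi\int\chi\big(h_k^{-1}(\theta)\big)\,d\theta\le8\pi\int n_k(\theta)\,d\theta\,,
\]
where $n_k(\theta)$ counts the spherical components of a regular level set. Let $Y_k$ be the union of all these spheres. The flux of $\omega_k$ through each of them is non-zero. So they are non-trivial in homology, and their areas are bounded below by some $a_0=a_0(Y)>0$. Thus $a_0\int n_k\le\int_{Y_k}|\omega_k|$.

The flux of $\omega$ through each sphere vanishes, so $\int_{Y_k}\langle\omega_k,\omega\rangle=0$ by the coarea formula. Hence $\|\omega_k\|_{L^2(Y_k)}\le\|\omega_k-\omega\|_{L^2(Y)}\to0$. Fatou's lemma completes the proof.
\end{proof}

In this section $c,C$ are absolute constants, and $\E$ is the expectation over a standard Gaussian vector $\xi$.

\begin{lemma}\label{L:map}
Suppose that $b(Y)\ge1$ and $R\ge-W$, with $W>0$ smooth, and let $0<\eps<1$. There are a smooth $u>0$ with $\int Wu=1$ and a smooth map $\zeta$ from $Y$ to the unit sphere of a Euclidean space such that, for all unit vectors $e$,
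\[
\int v(u)_+\le2\eps\,,\qquad\int u|\nabla\zeta|^2\le C\big(\eps-\F(u)\big)\,,\qquad\int Wu\langle\zeta,e\rangle^2\le\frac{C}{\eps\sqrt{b(Y)}}\,.
\]
\end{lemma}
\begin{proof}
Let $d=\dim\mathcal H$. Following Lewis \cite{Lew78}, we choose a basis $\Omega=(\omega_1,\dots,\omega_d)$ of $\mathcal H$ of maximal determinant subject to $\int W|\Omega|=1$. The first variation shows that the matrix $\Gamma=(\langle\omega_i,\omega_j\rangle)$ satisfies
\[
\int W\,\frac{\Gamma}{|\Omega|}=\frac1d\,\mathrm{Id}\,.
\]
Since $\Gamma$ is positive semi-definite of rank at most three, its Hilbert--Schmidt norm satisfies $|\Omega|^2\le\sqrt3|\Gamma|$. Let $\zeta_0=\Gamma/|\Gamma|$, and let $\mu$ be the probability measure with density $W|\Omega|$. As $0\le\langle\zeta_0(y),\zeta_0(y')\rangle\le1$, every unit vector $e$ satisfies
\begin{equation}\label{E:Lewis}
\Big(\int\langle\zeta_0,e\rangle^2d\mu\Big)^2\le\iint\langle\zeta_0(y),\zeta_0(y')\rangle^2\,d\mu\,d\mu\le\Big|\int\zeta_0\,d\mu\Big|^2\le\frac3d\,.
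\end{equation}

For $\delta>0$ and $\omega_\xi=\sum\xi_i\omega_i$, define
\[
\rho=\E\sqrt{|\omega_\xi|^2+\delta^2}\,,\qquad\zeta=\frac{(\Gamma,\delta^2)}{|(\Gamma,\delta^2)|}\,,\qquad J=\E\frac{|\nabla\omega_\xi|^2}{|\omega_\xi|}\,,
\]
where the last quotient is zero on $\{\omega_\xi=0\}$. The functions $\rho$ and $\zeta$ are smooth, and $(\E|\nabla\omega_\xi|)^2\le J\rho$ almost everywhere. First and second moments of Gaussian vectors are comparable, so $c(|\Omega|+\delta)\le\rho\le|\Omega|+\delta$ and
\[
\rho|\nabla\zeta|^2\le C|\nabla\Omega|^2/\rho\le CJ\,.
\]
The refined Kato inequality $|\nabla|\omega||^2\le\frac23|\nabla\omega|^2$ gives $|\nabla\rho|^2\le\frac23J\rho$. Averaging Lemma \ref{L:Stern} over $\xi$, we obtain $\F(\rho)\le-\frac13\int J+\delta\int|R|$. By this and \eqref{E:Lewis}, we can fix $\delta$ so small that
\[
\F(\rho)-\eps\int W\rho\le-\frac13\int J-c\eps\,,\qquad\int W\rho\langle\zeta,e\rangle^2\le\frac2{\sqrt d}\,.
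\]

Let $\psi\ge0$ minimise $\F(\psi^2)-\eps\int W\psi^2$ among functions with $|\psi|\le\sqrt\rho$. As a solution of an obstacle problem, $\psi$ lies in $W^{2,4}$ and satisfies $v(\psi^2)\le\eps W\psi^2$. Comparison with $\sqrt\rho$ gives
\[
\frac13\int J+c\eps\le\eps\int W\psi^2-\F(\psi^2)\le2\int W\psi^2\,.
\]
Since $\psi^2\le\rho$, the function $\psi^2/\int W\psi^2$ satisfies the three inequalities strictly. It remains to approximate $\psi$ in $W^{2,4}$ by smooth positive functions.
\end{proof}

By the second identity in \eqref{E:Gauss}, Theorem \ref{T:betti} is a consequence of the following statement.

\begin{proposition}
Suppose that $V\ge0$ is smooth on $(N,g)$, that $R\ge-V$, and that $-\Delta-V$ has at most one negative eigenvalue. Then $b(N)\le C$.
\end{proposition}
\begin{proof}
If $V\equiv0$, we replace it by a small positive constant. So $m=\int_NV>0$, and the constant functions span a negative direction. The quadratic form is non-negative on the functions with $\int V\phi=0$. Hence, for scalar or vector-valued $\phi$,
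\begin{equation}\label{E:Poincare}
\int_NV|\phi|^2\le D(\phi)+\frac1m\Big|\int_NV\phi\Big|^2\le D(\phi)+\max_{|e|=1}\int_NV\langle\phi,e\rangle^2\,.
\end{equation}
We fix a small absolute constant $\eps>0$, assume that $b(N)$ is sufficiently large in terms of $\eps$, and derive a contradiction.

The regular slices are non-empty. For $t>0$, $\inf_{\M_t}V$ is positive and non-decreasing, while $\sup_{\M_t}V$ is non-increasing. So there is a regular time $s$ with
\begin{equation}\label{E:Morrey}
tV\le1/\eps\quad\text{on }\M_{\le s}\,,\qquad s\max_{\M_s}V>1/(2\eps)\,.
\end{equation}
Apply Lemma \ref{L:map} to $Y=\M_s$ and $W=V$. Extend $u$ to $[0,s]$ by $\Box^*u=0$, and define $Z$ by $\Box^*(uZ)=0$ and $Z|_s=\zeta$. Then $|Z|\le1$. With $v=v(u)$, we have at all times
\[
\int Vu=1\,,\qquad\int v_+\le2\eps\,,\qquad-1\le\F(u)|_0\le\F(u)\le2\eps\,.
\]
Put $\theta=\eps+\int v_-|_0$, so that $\theta\le2$, and put $\beta=C/(\eps\sqrt{b(N)})$.

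\emph{Step 1: estimates for $Z$.} We claim that, at every time $t\in[0,s]$ and for every unit vector $e$,
\begin{equation}\label{E:Z}
\int u|\nabla Z|^2\le C\theta\,,\qquad\int u(1-|Z|^2)\le C\theta(s-t)\,,\qquad\int Vu\langle Z,e\rangle^2\le\beta\,.
\end{equation}
Define $h=h_\xi$ by $\Box^*(uh)=0$ and $h|_s=\frac12\sin\langle\xi,\zeta\rangle$. The quantity
\[
\tfrac12\F\big(u(1+h)\big)+\tfrac12\F\big(u(1-h)\big)=\F(u)+\int u\frac{|\nabla h|^2}{1-h^2}
\]
is non-decreasing in $t$. Hence $\E\int u|\nabla h_\xi|^2\le\int u|\nabla\zeta|^2|_s+2\theta\le C\theta$ at all times. By linearity $\E(\xi h_\xi)=\frac12\exp(-\frac12)Z$, and Bessel's inequality gives $|\nabla Z|^2\le C\,\E|\nabla h_\xi|^2$. This proves the first estimate. The other two follow from \eqref{E:dual}, since $\Box^*(u(1-|Z|^2))=2u|\nabla Z|^2$ and $\Box^*(u\langle Z,e\rangle^2)\le0$ by \eqref{E:chain}.

\emph{Step 2: a partition of unity that does not mix.} Choose finitely many unit vectors $z_i$ and smooth positive functions $p_i$ on $\M_s$ with
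\[
\sum p_i=1\,,\qquad\Big|\sum p_iz_i-Z\Big|\le\eps\,.
\]
Extend the $p_i$ by $\Box^*(up_i)=0$. Both relations then hold at all times. The unit vector $\eta=(\sqrt{p_i})_i$ satisfies, by Lemma \ref{L:Harnack},
\begin{equation}\label{E:eta}
4u|\nabla\eta|^2=\sum_iv(up_i)-v\le\frac{24u}{s-t}-v\,.
\end{equation}
We claim that, for every unit vector $e$,
\begin{equation}\label{E:light}
\int Vu\langle\eta,e\rangle^2\Big|_0\le C\eps\,.
\end{equation}

Let $s'=(1-\eps^2)s$. The function $\eps^{-1}-tV$ is non-negative and $\Box^*v\le0$, so \eqref{E:dual} gives $\frac{d}{dt}\int(\eps^{-1}-tV)v\ge-\int Vv$. Therefore
\[
-\int_0^{s'}\!\!\int Vv\le\frac1\eps\Big(\int v_+\Big|_{s'}-\F(u)\big|_0\Big)\le\frac2\eps\,.
\]
With \eqref{E:eta} we get $\int_0^{s'}\!\int Vu|\nabla\eta|^2\le C/\eps$.

To prove \eqref{E:light} we may assume that all $q_i=e_i^2$ are positive. Let $\delta=\eps^2$ and
\[
H=\sum_ip_i(1+p_i/q_i)^{-\delta}\,.
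\]
By Cauchy--Schwarz, $\langle\eta,e\rangle^2\le H\sum(q_i+p_i)=2H$. The second derivative of $p\mapsto p(1+p/q)^{-\delta}$ is at least $-2\delta/p$, so \eqref{E:chain} gives $\Box^*(uH)\le8\delta u|\nabla\eta|^2$. Thus
\[
\int VuH\Big|_0\le\int VuH\Big|_{s'}+C\eps\,.
\]
At a point of $\M_{s'}$, let $A$ be the set of indices with $\langle z_i,Z\rangle\ge\frac12$. The indices outside $A$ contribute to $H$ at most
\[
2\sum_ip_i\big(1-\langle z_i,Z\rangle\big)\le2(1-|Z|^2)+2\eps\,.
\]
The indices in $A$ contribute at most
\[
\sum_{i\in A}p_i^{1-\delta}q_i^\delta\le\Big(\sum_{i\in A}q_i\Big)^\delta\le\Big(4\sum_iq_i\langle z_i,Z\rangle^2\Big)^\delta.
\]
By \eqref{E:Morrey}, \eqref{E:Z} and Jensen's inequality, $\int VuH|_{s'}\le C\eps+(4\beta)^\delta$. We take $b(N)$ so large that $(4\beta)^\delta\le\eps$. This proves \eqref{E:light}, and it also gives $\beta\le\eps$.

The rest of the proof takes place at time zero. Let $\psi=\sqrt u$ and $\kappa=-v/(4u)$. Then
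\begin{equation}\label{E:psi}
-\Delta\psi+\kappa\psi\le\tfrac14V\psi\,,\qquad D(\psi)+\int\kappa\psi^2\le\tfrac14\,,\qquad\int\kappa_-\psi^2\le\eps\,.
\end{equation}
For a smooth function $\rho$ with $0\le\rho\le2\psi$, we apply \eqref{E:Poincare} to $\rho\eta$. By \eqref{E:eta} and \eqref{E:light},
\begin{equation}\label{E:form}
\int V\rho^2\le D(\rho)+\int\kappa\rho^2+\frac6s\int\rho^2+C\eps\,.
\end{equation}

\emph{Step 3: $\theta\le C\eps^{1/3}$.} By the second part of \eqref{E:Morrey}, there is a solution of $\Box^*k=0$, smooth and positive on $\M_s$, with $\int Vk=1$ and $\int k\le2\eps s$. Lemma \ref{L:Harnack} gives $\F(k)|_0\le48\eps$. For $a>0$, the function $\phi=a\sqrt k$ therefore satisfies
\[
\int V\phi^2=a^2\,,\qquad D(\phi)\le\big(\tfrac14+12\eps\big)a^2\,,\qquad\int\phi^2\le2\eps sa^2\,.
\]
Write $(\phi,\psi)=(r\cos\vartheta,r\sin\vartheta)$ and double the angle:
\[
\rho=r\sin2\vartheta=\frac{2\phi\psi}r\,,\qquad\rho'=r\cos2\vartheta=\frac{\phi^2-\psi^2}r\,.
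\]
By continuity we can choose $a$ with $\int V\rho'=0$. Since $\rho'\ge\phi-2\psi$, we then have $\int V\phi\le2\sqrt m$. On the other hand \eqref{E:Poincare} gives $\int V\phi\ge\frac12a\sqrt m$, so $a\le4$.

Note that $\rho\le2\min(\phi,\psi)$, that $\rho^2=4\psi^2-4\psi^4/r^2$, and that $D(\rho)+D(\rho')\le4D(\phi)+4D(\psi)$. Adding \eqref{E:form} for $\rho$ and the first inequality of \eqref{E:Poincare} for $\rho'$, we find
\begin{align*}
a^2+1=\int Vr^2&\le4D(\phi)+4D(\psi)+4\int\kappa\psi^2-4\int\kappa\frac{\psi^4}{r^2}+C\eps\\
&\le a^2+1-4\int\kappa\frac{\psi^4}{r^2}+C\eps\,.
\end{align*}
The main terms cancel exactly, and this is where the full strength of $R\ge-V$ is used. It follows that $\int\kappa_+\psi^4/r^2\le C\eps$. With $\lambda=\eps^{1/3}$, this gives $\int_{\{\psi>\lambda r\}}\kappa_+\psi^2\le C\lambda$.

Next, we test the first inequality of \eqref{E:psi} with $f=\min(r,\psi/\lambda)$. Since $-\langle\nabla\psi,\nabla f\rangle\le|\nabla\psi||\nabla r|$, we get $\int\kappa\psi f\le C$, and hence $\int\kappa_+\psi f\le C+\eps/\lambda\le C$. Thus $\int_{\{\psi\le\lambda r\}}\kappa_+\psi^2\le C\lambda$ as well, and
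\[
\theta=\eps+4\int\kappa_+\psi^2\le C\eps^{1/3}\,.
\]

\emph{Step 4: conclusion.} Let $\chi=1-|Z|^2$ and $\rho=\psi\chi$. By \eqref{E:psi},
\[
D(\rho)+\int\kappa\rho^2\le\int u|\nabla\chi|^2+\frac14\int V\rho^2\,.
\]
Inserting this into \eqref{E:form} and using \eqref{E:Z}, we obtain $\int Vu\chi^2\le C\theta$. Finally, \eqref{E:Poincare} for $\psi Z$ gives
\[
1-C\sqrt\theta\le\int Vu|Z|^2\le2D(\psi)+2\int u|\nabla Z|^2+\beta\le\frac12+C\theta\,.
\]
By Step 3, this is impossible if $\eps$ is small enough.
\end{proof}

\appendix

\section{Heat flows through singularities}\label{S:app}

Here we justify the use of the singular Ricci flow $\M$. Constants in this appendix may depend on $\M$ and on a time bound $T$. None of them enters the estimates above. We rely on three results.

\begin{enumerate}
\item[(a)] \cite[Theorem 1.3]{KL17}. On $\M_{\le T}$ the function $R$ is proper and bounded below, the slices have bounded volume, and points where $R$ is large have canonical neighbourhoods. In particular, the geometry near such points is bounded at the scale $R^{-1/2}$. Moreover, $\M$ is a limit of Ricci flows with surgery $\M^j$ starting at $N$. The convergence is smooth, by time-preserving diffeomorphisms whose domains and images contain $\{t\le T,\ R\le\bar R\}$ for any given $\bar R$ and all large $j$.
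\item[(b)] \cite[Theorem 1.4]{KL18}. The non-regular times in $[0,T]$ form a set of Minkowski dimension at most $\frac12$.
\item[(c)] \cite[Section 5]{Lai21}. Every point of $\M$ is the base point of a conjugate heat kernel $u$. It has mass one on each earlier slice, it satisfies Perelman's Harnack inequality, and $u|R|^n$ is bounded away from the base point for every $n$.
\end{enumerate}

If $t$ is regular and $j$ is large, (a) shows that $\M^j_t$ consists of a copy of $\M_t$ and of components of positive scalar curvature. Surgery splits connected sums and discards only manifolds that admit positive scalar curvature \cite{Per03,KL08}. This proves \eqref{E:top}. Since $R$ is proper, the usual proof of $R\ge-3/(2t)$ applies.

Call a function \emph{tame} if it is $O((1+|R|)^n)$ for some $n$, and \emph{rapidly decreasing} if it is $O((1+|R|)^{-n})$ for all $n$. All linear equations in this paper are solved by taking limits of Dirichlet problems on an exhaustion. The forward solutions $V$ and $B$ are bounded. By parabolic estimates at the curvature scale, their derivatives are tame.

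A backward solution with smooth data on a regular slice is dominated by a finite linear combination of kernels based slightly later. The same holds for $\tilde u$ and the $U_k$, because $V$ is bounded. By (c) and parabolic estimates, these solutions and all their derivatives are rapidly decreasing. For a non-negative solution $U$, so is $|\nabla U|^2/U$, because of the elementary inequality
\[
|\nabla U|^2\le CU\sup_{B_r}\big(|\nabla^2U|+r^{-2}U\big)
\]
at the centre of a ball $B_r$ of bounded geometry. The ratios $U_k/u$, $p_i$ and $1\pm h_\xi$ lie between positive constants, and $|Z|\le1$. It follows that every expression to which we applied $\Box^*$ is rapidly decreasing, as is the vector field in \eqref{E:Perelman}.

A non-negative backward solution is, on each component of a slice, either positive or identically zero. In the second case all these expressions are set equal to zero. The differential relations used above remain valid across this set in the sense of distributions. To see this, add to each solution $\delta$ times a positive local solution and let $\delta\to0$. The terms involving $|\nabla U|^2/U$ converge boundedly, and the term $-\frac23S^2U$ is handled by Fatou's lemma.

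Now let $\varphi$ be a cut-off function that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. By (a), the functions $\varphi(R/j)$ have compact support in $\M_{\le T}$ and uniformly tame derivatives. We insert them into any pairing of a tame function with a rapidly decreasing one. As the volume is bounded, the error terms tend to zero as $j\to\infty$. This proves \eqref{E:dual} in integrated form, and justifies the other integrations by parts. The forward maximum principle follows by pairing a subsolution with a kernel, and the backward one by pairing the positive part of a subsolution with the constant $1$.

\end{document}
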